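\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Kh}{\widehat K}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Error bounds and universality at the turning points of orthogonal polynomials with rough potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the polynomials orthogonal with respect to $e^{-2nV}$, where $V$ is only continuous, near a point at which the equilibrium measure obeys a power law. We bound the distance between the rescaled Christoffel--Darboux projection and a model projection that depends only on the local shape of the equilibrium problem. This proves universality at turning points of every order, with no smoothness of $V$ and no condition on the rest of the support. At a square-root edge we obtain a necessary and sufficient condition for the Airy kernel, and from it the Tracy--Widom law and the Plancherel--Rotach formula. The only global hypothesis there is that the modulus of continuity of $V$ be $o(\log^{-2}(1/t))$, and we show that the exponent $2$ cannot be lowered. For H\"older potentials, conditions at a single point give an error $O(n^{-c})$.
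\end{abstract}

\section{Introduction}

The formulas of Plancherel and Rotach \cite{PR} describe the Hermite polynomials of large degree outside the interval containing the zeros, inside it, and at its endpoints, the turning points. Shi, Nemes, Wang and Wong \cite{SNWW} attached computable error bounds to these formulas, and the Jacobi polynomials were treated in \cite{HLWW}. Both papers start from an exact integral representation. For a general weight $e^{-2nV}$ no such representation is available, and at a turning point even the leading term has been found only for smooth $V$.

The Airy limit at a square-root edge was proved for analytic potentials in \cite{DKMVZ,DG}. McLaughlin and Miller \cite{MM} obtained it when $V''$ is Lipschitz and the equilibrium measure is regular on finitely many intervals. Bourgade, Erd\H os and Yau \cite{BEY} obtained it for $C^4$ potentials with one interval, for all $\beta$-ensembles. At degenerate turning points the limits involve Painlev\'e transcendents. They are known for analytic potentials \cite{BI,CK,CV} and, for a quadratic zero of the density, for a class of smooth potentials \cite{Shch}. The picture is very different in the bulk, where local hypotheses suffice \cite{Lub,LL08}; see \cite{ELW} for the definitive results on a fixed measure. Levin and Lubinsky \cite{LL11} carried their methods to the soft edge and reduced the Airy limit to its diagonal case, which remained a hypothesis. One would like to know whether the local shape of the equilibrium problem determines the limit at every turning point. We show that it does under a very weak continuity condition, and that some such condition is needed.

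There are two difficulties. Without smoothness there is no local parametrix. Moreover, a soft edge feels the distant part of the weight: an excess of $n^{1/3}$ zeros near the edge moves it by one unit of the local scale. To deal with the first, we describe the weighted polynomials as a Toeplitz kernel, determined by the distribution function of the equilibrium measure, and transplant functions between two such kernels by one Cauchy integral. To deal with the second, we add or remove a small measure whose potential is negligible at the turning point and dominates every error made far from it. The link between Toeplitz kernels and spaces of entire functions is taken from Makarov and Poltoratski \cite{MP}. The discretization in Appendix~\ref{app} follows the method of Totik \cite{Tot}; compare \cite{LS,MNO}. The small measure plays the part of the fast decreasing polynomials of \cite{ST}.

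Let $\Sigma\subset\R$ be a closed interval and let $V$ be continuous on $\Sigma$, with $V(x)/\log|x|\to\infty$ if $\Sigma$ is unbounded. Put $V=+\infty$ off $\Sigma$. Let $p_0,p_1,\dots$ be the orthonormal polynomials for $e^{-2nV}$, and let
\[
K_n(x,y)=e^{-nV(x)-nV(y)}\sum_{j=0}^{n-1}p_j(x)p_j(y).
\]
This is the correlation kernel of the eigenvalues of an $n\times n$ Hermitian matrix $X$ with density proportional to $e^{-2n\operatorname{tr}V(X)}$. For a measure $\nu$ without atoms we write
\[
U^\nu(z)=\int\log|z-t|\,d\nu(t),\qquad N_\nu(x)=\int_0^xd\nu .
\]
The equilibrium measure $\mu$ is the unique compactly supported probability measure for which, after a constant is added to $V$,
\[
\varphi:=V-U^\mu\ge0\ \text{ on }\R,\qquad \varphi=0\ \text{ on }\supp\mu .
\]
Its potential is continuous \cite[Chapter I]{ST}. We fix a compact interval $\Delta$ that is a neighbourhood of $\supp\mu$ in $\Sigma$, and denote by $\omega$ the modulus of continuity of $V$ on $\Delta$.

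We place the point under study at the origin. Its local shape is described by numbers $\alpha>-1$, $c_->0$, $c_+\ge0$ and $\lambda\ge0$. Put $\kappa=\alpha+1$ and
\begin{equation}\label{model}
N(s)=\pm c_\pm|s|^\kappa/\kappa\quad(\pm s\ge0),\qquad \Phi(s)=\lambda s_+^\kappa .
\end{equation}
If $c_+>0$, we speak of an \emph{interior point} and set $\lambda=0$, $J=\R$, $\gamma=1$. If $c_+=0$, we speak of an \emph{edge} and set $J=(-\infty,0]$, $\gamma=1/2$. The value $\lambda=\infty$ is reserved for a \emph{hard edge}, where $0$ is the right endpoint of $\Sigma$. In that case conditions on $\varphi$ and pointwise statements about kernels refer to nonpositive arguments only. We consider two sets of hypotheses.
\begin{enumerate}[{Case} I:]
\item Near $0$, the measure $\mu$ is carried by $J$ and has a density with $\mu'(x)/|x|^\alpha\to c_\pm$ as $x\to0^\pm$. Also $\varphi(x)=\Phi(x)+o(|x|^\kappa)$, and
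\begin{equation}\label{modulus}
\omega(t)=o\big(\log^{-q}(1/t)\big)\quad(t\to0),\qquad q=\max(\kappa/\gamma-1,0).
\end{equation}
\item $V$ is H\"older continuous on $\Delta$, with any exponent, and for some $\vartheta>0$,
\[
N_\mu(x)=N(x)+O(|x|^{\kappa+\vartheta}),\qquad \varphi(x)=\Phi(x)+O(|x|^{\kappa+\vartheta})\qquad(x\to0).
\]
\end{enumerate}
In Case II the measure may be singular, and its support may have gaps accumulating at $0$. We prove that in both cases
\[
\Kh_n(s,t):=\delta K_n(\delta s,\delta t),\qquad \delta=n^{-1/\kappa},
\]
converges to a kernel that depends only on $(\alpha,c_\pm,\lambda)$. Our error bound concerns the leading term only. Unlike the bounds of \cite{SNWW}, it contains a constant that we do not compute, and for smooth $V$ it is weaker than what the Riemann--Hilbert method gives.

Section~\ref{sec:model} constructs the limiting kernels and Section~\ref{sec:bound} proves the error bound. Cases I and II are settled in Sections~\ref{sec:I} and~\ref{sec:II}, and the soft edge in Section~\ref{sec:soft}. Each of Sections~\ref{sec:bound}--\ref{sec:ex} ends with the theorem it proves. Section~\ref{sec:ex} contains examples, including the one showing that $q=2$ is sharp at a soft edge. Throughout, $c$ and $C$ are positive constants independent of $n$, $X\lesssim Y$ means $X\le CY$, and $\|\cdot\|$ is the norm of $L^2(\R)$ or the operator norm.

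\section{The limiting kernels}\label{sec:model}

Let $H^2_\pm\subset L^2(\R)$ be the Hardy spaces of the upper and lower half-planes. The Cauchy operators $C_\pm:L^2\to H^2_\pm$ are contractions with $C_+-C_-=I$. For a real measurable function $N'$ define the closed subspace
\[
H(N')=\{h\in L^2(\R):\ F_\pm:=he^{\pm i\pi N'}\in H^2_\pm\}.
\]
Since $F_+\perp F_-$ and $F_+-F_-=2ih\sin\pi N'$, every $h\in H(N')$ satisfies
\begin{equation}\label{sin}
\|h\|^2=2\|h\sin\pi N'\|^2,\qquad F_+=C_+(2ih\sin\pi N').
\end{equation}

Let $\nu$ be compactly supported with continuous potential. Let $g_\nu$ be the function that is analytic in each half-plane, has real part $U^\nu$, and has boundary values $U^\nu\mp i\pi N_\nu$. If the mass of $\nu$ is a positive integer, then
\begin{equation}\label{poly}
H(N_\nu)=\{pe^{-U^\nu}:\ p\text{ a polynomial of degree less than }\nu(\R)\}.
\end{equation}
Indeed, for such $p$ the function $pe^{-g_\nu}$ is bounded and $O(1/z)$, so it lies in $H^2_\pm$. Conversely, for $h\in H(N_\nu)$ the functions $F_\pm e^{g_\nu}$ have the same boundary values. They form an entire function that is $O((1+|z|)^{\nu(\R)}|\operatorname{Im}z|^{-1/2})$, hence a polynomial of the stated degree.

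We call $\nu$ \emph{admissible} if it is carried by an interval on which its density lies between $A^{-1}|s|^\alpha$ and $A|s|^\alpha$, and either this interval is $J$, or it is compact and $\nu(\R)$ is a positive integer. The measure $dN$ from \eqref{model} is admissible. The following lemma is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:fact}
If $\nu$ is admissible, there is a bounded analytic function $\Omega$ on $\C\setminus\R$ such that $1/\Omega$ is bounded in the upper half-plane and $\Omega_+e^{-i\pi N_\nu}=\Omega_-e^{i\pi N_\nu}$ a.e. The bounds depend only on $\alpha$ and $A$.
\end{lem}

It allows us to move functions from any space $H(N')$ into $H(N_\nu)$.

\begin{lem}\label{lem:move}
Let $\nu$ be admissible, let $N'$ be real and measurable, and put $d=\min(1,|N'-N_\nu|)$. For each $h'\in H(N')$ there is $h\in H(N_\nu)$ such that, for all $R\ge1$,
\[
\|h-h'\|\lesssim\|dh'\|,\qquad
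\|(h-h')\one_{[-R,R]}\|\lesssim\Big(\sup_{|s|\le2R^2}d(s)+R^{-1/2}\Big)\|h'\|.
\]
The constants depend only on $\alpha$ and $A$.
\end{lem}

\begin{proof}
Let $E=\Omega_+e^{-i\pi N_\nu}=\Omega_-e^{i\pi N_\nu}$, so that $|E|\asymp1$. Put $F'_\pm=h'e^{\pm i\pi N'}$ and
\[
u=e^{-i\pi N_\nu}F'_+-e^{i\pi N_\nu}F'_-=2ih'\sin\pi(N'-N_\nu).
\]
The functions $G_\pm=\Omega_\pm C_\pm(u/E)$ belong to $H^2_\pm$, and $e^{-i\pi N_\nu}G_+-e^{i\pi N_\nu}G_-=u$. Hence
\[
h:=e^{-i\pi N_\nu}(F'_+-G_+)=e^{i\pi N_\nu}(F'_--G_-)
\]
belongs to $H(N_\nu)$, and
\[
h-h'=h'\big(e^{i\pi(N'-N_\nu)}-1\big)-E\,C_+(u/E).
\]
As $|u|\lesssim d|h'|$, the first bound follows. For the second, split $u$ at $|t|=2R^2$. By the Cauchy--Schwarz inequality, the Cauchy integral of the outer part is $O(\|h'\|/R)$ on $[-R,R]$.
\end{proof}

\begin{lem}\label{lem:reg}
Let $L\ge1$, and suppose that $N'=N_\nu$ on $[-2L,2L]$, where $\nu$ is carried by that interval and has density at most $A(1+|s|^\alpha)$. Then each $h\in H(N')$ equals $fe^{-U^\nu}$ on $(-2L,2L)$, where $f$ is analytic in $|z|<2L$ and $|f|\lesssim\|h\|$ in $|z|\le3L/2$. In particular, the H\"older norm of $h$ on $[-L,L]$ with exponent $\theta=\frac12\min(\kappa,1)$ is $O(\|h\|)$. The constants depend only on $\alpha$, $A$ and $L$.
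\end{lem}

\begin{proof}
The functions $F_\pm e^{g_\nu}$ have the common boundary values $he^{U^\nu}$ on $(-2L,2L)$, so they form one analytic function $f$ in the disc. The $H^2$ bounds on horizontal lines give $\iint_{|z|<2L}|f|^2\lesssim\|h\|^2$. Finally, the bound on the density makes $U^\nu$ H\"older continuous with exponent $\theta$.
\end{proof}

For the data \eqref{model} we now define
\[
\cH=e^{-\Phi}H(N)\subset L^2(\R).
\]
Since $N=0$ off $J$ and $\Phi=0$ on $J$, \eqref{sin} gives $\|h\|^2\le2\|e^{-\Phi}h\|^2$ on $H(N)$. Thus $\cH$ is closed. By Lemma~\ref{lem:reg}, the space $H(N)$ with the norm $\|e^{-\Phi}h\|$ has a reproducing kernel $k(s,t)$, locally bounded and locally H\"older continuous. It is real because $H(N)$ is invariant under conjugation. The orthogonal projection $P$ onto $\cH$ has the kernel
\begin{equation}\label{K}
K(s,t)=e^{-\Phi(s)}k(s,t)e^{-\Phi(t)} .
\end{equation}
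We measure its tails by
\[
\cT_L(R)^2=\int_{|s|>R}\int_{-L}^Lk(s,t)^2\,dt\,ds .
\]
Because $\int k(s,t)^2ds\le2k(t,t)$, we have $\cT_L(R)\to0$ as $R\to\infty$.

\section{The error bound}\label{sec:bound}

\subsection*{Global estimates}
The roughness of $V$ enters through the single number
\begin{equation}\label{m}
m=\log(n+1)+\min_{0<t\le t_0}\{n\omega(t)+\log(1/t)\},\qquad t_0=\min(1,|\Delta|/2).
\end{equation}
Let $x\in\Delta$ and $t\le t_0$. One radius of the disc $|z-x|<t$ lies in $\Delta$, and $U^\mu\le V(x)+\omega(t)$ on it. The two-constants theorem in the slit disc gives
\begin{equation}\label{slit}
U^\mu(z)\le V(x)+\omega(t)+C(|z-x|/t)^{1/2},\qquad |z-x|\le t .
\end{equation}
Take the minimizing $t$ in \eqref{m} and put $\varepsilon=t/n^2$, so that $\log(1/\varepsilon)\le2m$. Then
\begin{equation}\label{up}
nU^\mu(z)\le nV(x)+m+C,\qquad x\in\Sigma,\ |z-x|\le\varepsilon .
\end{equation}
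For $x\notin\Delta$ this holds because $U^\mu$ is Lipschitz away from $\supp\mu$.

Let $\deg p<n$, and let the maximum $B$ of $|p|e^{-nV}$ on $\supp\mu$ be attained at $x_*$. By the maximum principle $|p|\le Be^{nU^\mu}$ in $\C$, and since $\deg p<n$ we may insert a factor $C/(1+|z|)$. By \eqref{up} and Cauchy's estimate, $|p|\ge\frac12Be^{nV(x_*)}$ within distance $c\varepsilon e^{-m}$ of $x_*$. At the points of $\Delta$ within that distance, $nV\le nV(x_*)+m$. Integrating over them bounds $B$, and we obtain
\begin{equation}\label{BM}
|p(z)|e^{-nU^\mu(z)}\le\frac{e^{Cm}}{1+|z|}\,\|pe^{-nV}\|,\qquad z\in\C .
\end{equation}

We also need a crude discretization. Let $\xi$ be a compactly supported measure of integer mass without atoms. Let $W_\xi$ be the monic polynomial with one zero in $\supp\xi$ at each of the levels $\frac12,\frac32,\dots$ of the distribution function of $\xi$. Integration by parts shows that
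\begin{equation}\label{var}
\Big|\sum_{W_\xi(t)=0}f(t)-\int f\,d\xi\Big|\le\text{the total variation of $f$ on }\supp\xi .
\end{equation}

\subsection*{The local hypothesis}
We pass to the variable $s=x/\delta$. Let $\mu_n$ be the image of $n\mu$, and let $Q(s)=nV(\delta s)-n\log\delta$, so that $Q(s)-U^{\mu_n}(s)=n\varphi(\delta s)$. Then $\Kh_n$ is the kernel of the orthogonal projection $P_n$ onto
\[
\cH_n=\{pe^{-Q}:\deg p<n\}.
\]
We allow $\mu_n$ to be replaced near the origin by a more regular measure.

\medskip\noindent
{\bf Hypothesis (H).} There are a number $\rho\in[1,1/\delta]$ and a measure $\nu$ of mass $n$ with the following properties. Outside $[-\rho,\rho]$ we have $\nu=\mu_n$. On $[-\rho,\rho]$ the measure $\nu$ has a density between $A^{-1}|s|^\alpha\one_J$ and $A|s|^\alpha\one_J$. Moreover $|U^\nu-U^{\mu_n}|\le A$ on $\R$, and $\varphi_n:=Q-U^\nu\le A$ on $J\cap[-\rho,\rho]$.

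\medskip
By the maximum principle, $|U^\nu-U^{\mu_n}|\le A$ in all of $\C$. Thus the rescaled forms of \eqref{up} and \eqref{BM} hold for $U^\nu$, and $\varphi_n\ge-A$. Put
\begin{equation}\label{dn}
\eta=m\rho^{-\min(\gamma,\kappa)},\qquad
d_n(s)=|N_\nu(s)-N(s)|+|e^{-\varphi_n(s)}-e^{-\Phi(s)}|+\eta(1+|s|)^\gamma .
\end{equation}
For $R\ge L\ge1$ we shall estimate $(P_n-P)\one_{[-L,L]}$ by
\begin{equation}\label{E}
\cE=\cT_L(R)+R^{-1/2}+D,\qquad D=\sup_{|s|\le2R^2}d_n(s).
\end{equation}
The operator has norm at most $2$, so we may assume that $D$ is as small as we please. Then $\eta$ is small and $\rho$ is large compared with $R^2$.

\subsection*{The compensating measure}
Let $M=\lceil C_1m\rceil$, where the constant $C_1$ is chosen below. Let $\beta_0$ be the measure of mass $M$ on $J\cap[-\rho/4,\rho/4]$ with density proportional to $|s|^{\gamma-1}$. Then $U^{\beta_0}(s)-U^{\beta_0}(0)=Mf(s/\rho)$, where $f$ depends only on $\gamma$ and
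\[
0\le f(s)\lesssim|s|^\gamma\quad(s\in\R),\qquad f(s)\ge c\quad(|s|\ge1/4).
\]
Indeed, for $\gamma=1$ the function $f$ is even and $f'(s)=2\log|(4s+1)/(4s-1)|>0$ for $s>0$. For $\gamma=1/2$ we have $f(s)=2\int_0^{1/2}\log|1+s/y^2|\,dy$. The claims are then clear for $s>0$, and for $s<0$ they reduce to the case $\gamma=1$ in the variable $\sqrt{-s}$.

We form $\beta$ from $\beta_0$ by spreading the mass in $|s|\le1$ uniformly over $J\cap\{1\le|s|\le2\}$. That mass is $O(\eta)$, and the potential changes by $O(\eta)$ uniformly. Hence $v=U^\beta-U^{\beta_0}(0)$ satisfies
\begin{equation}\label{v}
v\ge-C\eta,\qquad |v(s)|+|N_\beta(s)|\lesssim\eta(1+|s|)^\gamma,\qquad v(s)\ge cM-C\eta\quad(|s|\ge\rho/4),
\end{equation}
where $c$ is absolute. The density of $\beta$ vanishes for $|s|<1$. On the rest of its support it is $O(M\rho^{-\gamma}|s|^{\gamma-1})=O(\eta|s|^\alpha)$. As $\eta$ is small, $\beta\le\nu/2$.

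\subsection*{From polynomials to the model}
Let $\psi=pe^{-Q}\in\cH_n$ with $\|\psi\|=1$, and put
\begin{equation}\label{hplus}
h^+=pe^{-U^\nu-v},\qquad\text{so that}\qquad \psi=h^+e^{v-\varphi_n}.
\end{equation}
By \eqref{poly}, $h^+\in H(N_{\nu+\beta})$. We claim that
\begin{equation}\label{hbound}
\|h^+\|\lesssim1 .
\end{equation}
On $J\cap[-\rho,\rho]$ we have $|h^+|\lesssim|\psi|$. By \eqref{BM} and \eqref{v}, the norm of $h^+$ over $|s|\ge\rho/4$ is $O(e^{Cm-cM})$, which is $O(1)$ if $C_1$ is large. This proves \eqref{hbound} at an interior point. At an edge the interval $[0,\rho]$ remains. There $N_{\nu+\beta}=0$, so \eqref{hbound} follows from \eqref{sin}.

Since $|N_{\nu+\beta}-N|\lesssim d_n$, Lemma~\ref{lem:move} provides $h\in H(N)$ with $\|h\|\lesssim1$ and $\|(h-h^+)\one_{[-R,R]}\|\lesssim D+R^{-1/2}$. On $[-R,R]$ we also have $|e^{v-\varphi_n}-e^{-\Phi}|\lesssim D$. Therefore $\widetilde\psi=e^{-\Phi}h\in\cH$ satisfies
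\begin{equation}\label{first}
\|\psi-\widetilde\psi\|\lesssim1,\qquad \|(\psi-\widetilde\psi)\one_{[-R,R]}\|\lesssim D+R^{-1/2}.
\end{equation}

\subsection*{From the model to polynomials}
Choose $\rho'\in[\rho/2,\rho]$ so that the restriction $\nu_0$ of $\nu$ to $[-\rho',\rho']$ has integer mass. Put $\nu_1=\nu-\nu_0$ and $W=W_{\nu_1}$, and let $e(s)=\log|W(s)|-U^{\nu_1}(s)$. The support of $\nu_1$ lies in $\rho/2\le|t|\le C/\delta$. Applying \eqref{var} to $\log|t|$ and to $\log|1-s/t|$ gives
\[
|e(0)|\lesssim m,\qquad |e(s)-e(0)|\lesssim|s|/\rho\quad(|s|\le\rho/4).
\]
Next let $\delta s\in\Sigma$ and $z=s+i\varepsilon/\delta$. Both $|W|$ and $U^{\nu_0}$ increase when $s$ is replaced by $z$. The variation of $\log|z-t|$ on $\supp\nu_1$ is $O(m)$. So \eqref{var} and \eqref{up} give
\[
\log|W(s)|+U^{\nu_0}(s)\le U^\nu(z)+Cm\le Q(s)+Cm .
\]
Define
\[
\Lambda=\pm e^{-e(0)}\,We^{U^{\nu_0}-v-Q},
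\]
with the sign that makes $\Lambda(0)$ positive. For $|s|\le\rho/4$ we have $\Lambda=\exp(e(s)-e(0)-v-\varphi_n)$. For $|s|\ge\rho/4$ we have $|\Lambda|\lesssim e^{Cm-cM}\lesssim1$ if $C_1$ is large. This fixes $C_1$. Note that $|s|/\rho\lesssim\eta|s|^\gamma$ in the first range and $1\lesssim\eta|s|^\gamma$ in the second. Consequently
\begin{equation}\label{Lambda}
|\Lambda|\lesssim1,\qquad |\Lambda-e^{-\Phi}|\lesssim\min(1,d_n)\qquad\text{on }\R .
\end{equation}

The measure $\nu_0-\beta$ is admissible with constant $2A$, and $\min(1,|N_{\nu_0-\beta}-N|)\lesssim\min(1,d_n)$. Given $h\in H(N)$, Lemma~\ref{lem:move} provides $h^-\in H(N_{\nu_0-\beta})$ with $\|h^--h\|\lesssim\|\min(1,d_n)h\|$. By \eqref{poly}, $h^-$ is $e^{-U^{\nu_0}+v}$ times a polynomial of degree less than $\nu_0(\R)-M$. Since $\deg W=n-\nu_0(\R)$, it follows that $\Lambda h^-\in\cH_n$. With \eqref{Lambda} we conclude that
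\begin{equation}\label{second}
\dist(e^{-\Phi}h,\cH_n)\lesssim\|\min(1,d_n)h\|\le D\|h\|+\|h\one_{|s|>R}\| .
\end{equation}

\subsection*{Comparison of the projections}
Let $u$ be supported in $[-L,L]$ with $\|u\|\le1$, and write $Pu=e^{-\Phi}h$. Then $\|h\|\le\sqrt2$ and $\|h\one_{|s|>R}\|\le\cT_L(R)$. By \eqref{second}, $\|(I-P_n)Pu\|\lesssim\cE$.

The function $\chi=(I-P)u$ is orthogonal to $\cH$ and equals $-Pu$ outside $[-L,L]$. For a unit vector $\psi\in\cH_n$, \eqref{first} gives
\[
|\langle\psi,\chi\rangle|=|\langle\psi-\widetilde\psi,\chi\rangle|\lesssim D+R^{-1/2}+\cT_L(R).
\]
Thus $\|P_n(I-P)u\|\lesssim\cE$. Since $P_n-P=P_n(I-P)-(I-P_n)P$, we have $\|(P_n-P)u\|\lesssim\cE$.

To pass to pointwise values, let $k_n(s,t)=\sum_jh_j^+(s)h_j^+(t)$, where the $h_j^+$ correspond under \eqref{hplus} to a real orthonormal basis of $\cH_n$. Then
\begin{equation}\label{kn}
\Kh_n(s,t)=e^{v(s)-\varphi_n(s)}\,k_n(s,t)\,e^{v(t)-\varphi_n(t)} .
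\end{equation}
By \eqref{hbound} and Lemma~\ref{lem:reg}, $k_n$ is bounded and $\theta$-H\"older on $[-L,L]^2$, uniformly in $n$. Hence $\Kh_n-K$ differs there by $O(D)$ from $e^{-\Phi(s)-\Phi(t)}(k_n-k)$, which is uniformly $\theta$-H\"older. The operator bound shows that the mean of $\Kh_n-K$ over a square of side $\ell\le1$ is $O(\cE/\ell)$. So $|\Kh_n-K|\lesssim\cE/\ell+\ell^\theta$, and we take $\ell=\cE^{1/(1+\theta)}$. We have proved the following.

\begin{thm}\label{thm:bound}
Assume {\rm(H)}, let $R\ge L\ge1$, and define $\cE$ by \eqref{m}, \eqref{dn} and \eqref{E}. Then
\[
\|(P_n-P)\one_{[-L,L]}\|\le C\cE .
\]
If $\cE\le c$, then also
\[
|\Kh_n(s,t)-K(s,t)|\le C\cE^{\theta/(1+\theta)},\qquad |s|,|t|\le L,\quad\theta=\tfrac12\min(\kappa,1).
\]
The constants depend on $V$, $A$, $L$ and the data \eqref{model}, but not on $n$, $\rho$, $\nu$ or $R$.
\end{thm}

\section{Case I: $\mu'(x)\sim c_\pm|x|^\alpha$}\label{sec:I}

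Hypothesis (H) holds for large $n$ with $\nu=\mu_n$ and $\rho=r/\delta$, where $r>0$ is small and fixed. Since $\min(\gamma,\kappa)/\kappa=1/(1+q)$, we have $\eta\asymp mn^{-1/(1+q)}$. In \eqref{m} take $\log(1/t)=an^{1/(1+q)}$ with $a>0$ fixed. By \eqref{modulus}, $m\le(a+o(1))n^{1/(1+q)}$. As $a$ is arbitrary, $\eta\to0$.

The local assumptions say that $N_\nu(s)=nN_\mu(\delta s)\to N(s)$ and $\varphi_n(s)=n\varphi(\delta s)\to\Phi(s)$, locally uniformly. Hence $d_n\to0$ locally uniformly. Letting first $n$ and then $R$ tend to infinity in Theorem~\ref{thm:bound} gives our first universality theorem.

\begin{thm}\label{thm:I}
In Case I, $\delta K_n(\delta s,\delta t)\to K(s,t)$ locally uniformly, where $\delta=n^{-1/\kappa}$. The limit \eqref{K} depends only on $\alpha$, $c_-$, $c_+$ and $\lambda$.
\end{thm}

\section{Case II: $N_\mu(x)=N(x)+O(|x|^{\kappa+\vartheta})$}\label{sec:II}

Now $m\lesssim\log n$. For $x\in\supp\mu$ and small $y>0$, we use \eqref{slit} with $t=\sqrt y$ and find, for some $a\in(0,1)$,
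\begin{equation}\label{holder}
\tfrac12\log2\cdot\mu([x-y,x+y])\le U^\mu(x+iy)-U^\mu(x)\lesssim y^a .
\end{equation}
Thus $N_\mu$ is H\"older continuous.

Put $\rho=\delta^{-\vartheta/(2\kappa+2\vartheta)}$ and $e_n=\rho^{\kappa+\vartheta}\delta^\vartheta=\delta^{\vartheta/2}$. On $[-\rho,\rho]$ the assumptions give
\[
N_{\mu_n}(s)=N(s)+O(e_n),\qquad n\varphi(\delta s)=\Phi(s)+O(e_n).
\]
Let $\nu$ be obtained from $\mu_n$ by replacing its restriction to $[-\rho,\rho]$ with the multiple of $dN$ on that interval that has the same mass. The factor is $1+O(e_n\rho^{-\kappa})$. Hence $N_\nu=N+O(e_n)$ on $[-\rho,\rho]$, and the distribution function of $\nu-\mu_n$ is $O(e_n)$. Integration by parts gives
\[
|U^\nu(s+iy)-U^{\mu_n}(s+iy)|\lesssim e_n\log(2+\rho/y).
\]
Take $y=n^{-C}$ with $C$ large. By \eqref{holder} and the form of $dN$, each of the two potentials changes by $O(e_n)$ between $s+iy$ and $s$. Therefore $|U^\nu-U^{\mu_n}|\lesssim e_n\log n$ on $\R$. So (H) holds, and
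\[
d_n(s)\lesssim\big(e_n+\rho^{-\min(\gamma,\kappa)}(1+|s|)^\gamma\big)\log n,\qquad|s|\le\rho .
\]
If $R$ is a sufficiently small positive power of $n$, then $D$ is bounded by a negative power of $n$. Theorem~\ref{thm:bound} now yields the following.

\begin{thm}\label{thm:II}
In Case II there is $c>0$, depending only on $\alpha$ and $\vartheta$, such that for every $L\ge1$ and all large $n$,
\[
\sup_{|s|,|t|\le L}|\delta K_n(\delta s,\delta t)-K(s,t)|\lesssim\big(n^{-c}+\cT_L(n^c)\big)^{\theta/(1+\theta)} .
\]
In particular, the conclusion of Theorem~\ref{thm:I} holds.
\end{thm}

\section{The soft edge: $\alpha=1/2$}\label{sec:soft}

After an affine change of variable we may take $c_-=1/\pi$ and $c_+=0$. Then $\delta=n^{-2/3}$ and $q=2$. The Gaussian potential falls under Case I with $\lambda=2/3$. For that potential, $\Kh_n$ converges to
\[
K_{\Ai}(s,t)=\frac{\Ai(s)\Ai'(t)-\Ai'(s)\Ai(t)}{s-t}
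\]
by the classical Plancherel--Rotach formula; see \cite{TW}. Hence $K=K_{\Ai}$ when $\lambda=2/3$, and we fix this value. The asymptotics of the Airy function give $k(s,t)=O(|s|^{-3/4})$ for bounded $t$, so that $\cT_L(R)\lesssim R^{-1/4}$.

\subsection*{The condition on $V$}
Let $\mu^0$ be a semicircular measure with right endpoint $0$ and density asymptotic to $\sqrt{-x}/\pi$. Its potential is a linear function minus $\frac23x_+^{3/2}$, up to $O(x^2)$. The difference $U^\mu-U^{\mu^0}$ equals a linear function plus
\[
\int\Big(\log\Big|1-\frac xt\Big|+\frac xt\Big)\,d(\mu-\mu^0)(t)
=-\,\mathrm{p.v.}\!\int\frac{x^2\,(N_\mu-N_{\mu^0})(t)}{t^2(t-x)}\,dt .
\]
Under the assumption on $\mu$ in Case I, the left side is $o(|x|^{3/2})$, by the substitution $t=|x|y$ and dominated convergence. Under the assumptions on $\omega$ and $\mu$ in Case II, with $\vartheta<1/2$, the right side is $O(|x|^{3/2+\vartheta}\log(1/|x|))$. Here we use \eqref{holder} on the interval $|t-x|\le|x|^C$. Thus in both cases
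\[
U^\mu(x)=U^\mu(0)+a_0x-\tfrac23x_+^{3/2}+o(|x|^{3/2})
\]
for some $a_0$, with a power saving in Case II. Now $V=U^\mu$ at points that accumulate at $0$ from the left. It follows that $\varphi=\Phi+o(|x|^{3/2})$ if and only if
\begin{equation}\label{flat}
V(x)=V(0)+ax+o(|x|^{3/2})\qquad\text{for some }a .
\end{equation}
In Case II, an error $O(|x|^{3/2+\vartheta})$ in \eqref{flat} gives the required condition on $\varphi$, with $\vartheta/2$ in place of $\vartheta$.

Condition \eqref{flat} is also necessary. Assume the hypotheses of Case I on $\mu$ and $\omega$, and suppose that $\Kh_n\to K_{\Ai}$ locally uniformly. The bound \eqref{hbound} does not involve the behaviour of $\varphi$ to the right of $0$. By Lemma~\ref{lem:reg} with $L=2$,
\[
k_n(s,t)=e^{-U_n(s)}f_n(s,t)e^{-U_n(t)},
\]
where the $f_n$ are analytic and uniformly bounded for $|s|,|t|<3$, and $U_n$ is the potential of $\nu+\beta$ restricted to $[-4,4]$. The kernel $k$ has the same form, and $U_n$ converges uniformly to the corresponding potential. On $[-2,0]^2$ we have $\varphi_n=0$, so $k_n\to k$ there by \eqref{kn}. Vitali's theorem extends the convergence to $[-2,2]^2$. Since $k(s,s)>0$, \eqref{kn} now shows that $n\varphi(\delta s)\to\frac23s^{3/2}$ uniformly on $[1,2]$. Hence $\varphi(x)\sim\frac23x^{3/2}$ as $x\to0^+$, which is \eqref{flat}.

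\subsection*{The largest eigenvalue}
Assume Case I or Case II, and suppose in addition that $\varphi>0$ on $(0,\infty)$. Then $N_{\nu+\beta}=0$ on $(0,\infty)$, and \eqref{sin} and \eqref{hbound} give $|h^+(s)|\lesssim1$ for $s\ge1$. For $1\le s\le1/\delta$ we have $\varphi_n(s)\ge cs^{3/2}-C$ and $v(s)\lesssim\sqrt s$. So $\Kh_n(s,s)\lesssim e^{-cs^{3/2}}$ in this range. For $x\ge1$ we have $\varphi(x)\ge c\log(1+x)$, and \eqref{BM} gives $K_n(x,x)\le e^{Cm}(1+x)^{-cn}$. Therefore
\begin{equation}\label{tail}
\lim_{S\to\infty}\limsup_{n\to\infty}\int_S^\infty s\,\Kh_n(s,s)\,ds=0 .
\end{equation}
The probability that no eigenvalue exceeds $\delta S$ is $\det(I-\Kh_n)_{L^2(S,\infty)}$. By Hadamard's inequality, the integrands in its Fredholm series are bounded by products of diagonal values of $\Kh_n$. These converge in $L^1(S,\infty)$ by \eqref{tail}. So the determinant tends to the Tracy--Widom distribution function $F_2(S)=\det(I-K_{\Ai})_{L^2(S,\infty)}$.

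\subsection*{The polynomial $p_n$}
We keep the last assumptions and put $\psi_j(s)=p_j(\delta s)e^{-nV(\delta s)}$. Fix $t_1\ne t_2$ with $K_{\Ai}(t_1,t_2)\neq0$. By the Christoffel--Darboux formula, the two functions $(s-t_j)\Kh_n(s,t_j)$ lie in the span of $\psi_n$ and $\psi_{n-1}$. They converge to a basis of the span of $\Ai$ and $\Ai'$, so for large $n$ they span the former space. Normalize $\psi_n$ to have maximum modulus $1$ on $[-1,0]$. Then every subsequence has a further subsequence converging locally uniformly to some $f=b_1\Ai+b_2\Ai'\neq0$.

The function $f$ changes sign at some point $s_*$, so along this subsequence $\psi_n$ has zeros $s_n\to s_*$. Now $\Kh_n(s,s_n)$ is a multiple of $\psi_n(s)/(s-s_n)$, and orthogonality gives
\[
\int(s-s_n)\Kh_n(s,s_n)^2\,ds=0 .
\]
The part of the integral over $s>s_n$ is bounded, by \eqref{tail} and $\Kh_n(s,t)^2\le\Kh_n(s,s)\Kh_n(t,t)$. By Fatou's lemma, $\int_{-\infty}^0|s|K_{\Ai}(s,s_*)^2ds<\infty$. Since $\Ai'(s)$ oscillates with amplitude of order $|s|^{1/4}$ as $s\to-\infty$, this forces $\Ai(s_*)=0$. Then $f(s_*)=0$ gives $b_2=0$. Undoing the affine change of variable, we arrive at the following theorem.

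\begin{thm}\label{thm:soft}
Let $b$ be an interior point of $\Sigma$, let $c_0>0$, and put $\delta=(c_0n)^{-2/3}$.
\begin{enumerate}[\rm(a)]
\item Suppose that $\omega(t)=o(\log^{-2}(1/t))$, that $\mu$ has no mass immediately to the right of $b$, and that immediately to the left it has a density asymptotic to $c_0\sqrt{b-x}/\pi$. Then
\begin{equation}\label{airy}
\delta K_n(b+\delta s,b+\delta t)\to K_{\Ai}(s,t)\qquad\text{locally uniformly}
\end{equation}
if and only if $V(x)=V(b)+a(x-b)+o(|x-b|^{3/2})$ for some $a$.
\item Suppose that $V$ is H\"older continuous on $\Delta$ and that, for some $a$ and some $\vartheta\in(0,1/2)$, as $x\to0^+$,
\begin{gather*}
\mu([b-x,b])=\frac{2c_0}{3\pi}x^{3/2}+O(x^{3/2+\vartheta}),\qquad \mu([b,b+x])=O(x^{3/2+\vartheta}),\\
V(b\pm x)=V(b)\pm ax+O(x^{3/2+\vartheta}).
\end{gather*}
Then \eqref{airy} holds with error $O(n^{-c})$ on compact sets, where $c>0$ depends only on $\vartheta$.
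\item Suppose that {\rm(b)} applies, or that {\rm(a)} applies and its condition on $V$ holds. If $\varphi>0$ on $(b,\infty)$, then the largest eigenvalue $x_{\max}$ satisfies $\mathbb P(x_{\max}\le b+\delta S)\to F_2(S)$. Moreover, there are constants $A_n\ne0$ such that, locally uniformly in $s$,
\[
p_n(b+\delta s)\,e^{-nV(b+\delta s)}=A_n\big(\Ai(s)+o(1)\big).
\]
\end{enumerate}
\end{thm}

\section{Examples}\label{sec:ex}

Once the limit has been computed for one potential, Theorems~\ref{thm:I} and~\ref{thm:II} give it for all potentials in Cases I and II with the same local data, up to a dilation. The table lists some instances. The last column is the exponent in \eqref{modulus}.

\begin{center}
\begin{tabular}{lllc}\hline
point & local data & limiting kernel & $q$\\ \hline
bulk & $\alpha=0$, $c_+=c_-$ & sine & $0$\\
hard edge & $\alpha=-1/2$, $\lambda=\infty$ & Bessel of order $0$ & $0$\\
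soft edge & $\alpha=1/2$, $\lambda=2\pi c_-/3$ & Airy & $2$\\
closing gap & $\alpha=2$, $c_+=c_-$ & Painlev\'e II \cite{BI,CK} & $2$\\
critical edge & $\alpha=5/2$, $\lambda=2\pi c_-/7$ & Painlev\'e I hierarchy \cite{CV} & $6$\\ \hline
\end{tabular}
\end{center}
In the last two rows the double scaling parameters are zero. Every choice of the data \eqref{model} occurs. Indeed, a compactly supported probability measure $\mu$ with continuous potential is the equilibrium measure of $V=U^\mu+\varphi$, for any continuous $\varphi\ge0$ that vanishes on $\supp\mu$ and grows fast enough.

When $q=0$, continuity of $V$ is enough. We now show that this is false at a soft edge, even if $V$ is analytic there. Fix $0<\tau<2$. Let $\mu^0$ be the semicircle law on $[-1,0]$, and let $V_0$ be the quadratic polynomial equal to $U^{\mu^0}$ on that interval. Let $\mu^1$ be the Cantor measure on the middle-thirds set $E\subset[-4,-3]$. Put $\mu=(\mu^0+\mu^1)/2$ and $V=U^\mu+\varphi$, where
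\[
\varphi(x)=\begin{cases}\frac12\big(V_0(x)-U^{\mu^0}(x)\big),&x\ge-1,\\[1mm]
\sqrt{-1-x}\;\log^{-\tau}\big(e+1/\dist(x,E)\big),&x<-1 .\end{cases}
\]
Then $\mu$ is the equilibrium measure of $V$, and $V$ is analytic on $(-1,\infty)$. Since $U^\mu$ is H\"older continuous, $\omega(t)=O(\log^{-\tau}(1/t))$.

Let $\widehat\mu^1$ be the balayage of $\mu^1$ onto $[-1,0]$. Up to a constant, $U^{\widehat\mu^1}-U^{\mu^1}$ is the Green potential $G$ of $\mu^1$ in $\C\setminus[-1,0]$. The function $G$ is bounded and H\"older continuous. It satisfies $0\le G(x)\lesssim\dist(x,[-1,0])^{1/2}$ on $\R$ and $G(x)\asymp\sqrt x$ on $[0,1]$. Choose $a$ with $1/3<a<1/(1+\tau)$, and put $M=n^a$ and $Y=Mn^{-1/3}$. For large $n$,
\[
\xi=n\mu+M(\widehat\mu^1-\mu^1)
\]
is a positive measure of mass $n$. Let $p$ be $W_\xi$ with its leftmost zero removed. Apply \eqref{var} to $\log|z-t|$, first with $z=x+in^{-C}$ and then with $z=x\in[1/n,1]$. After multiplying $p$ by a constant, we get
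\[
|p|e^{-nV}\le n^Ce^{MG-n\varphi}\ \text{ on }\R,\qquad |p|e^{-nV}\ge n^{-C}e^{MG-n\varphi}\ \text{ on }[1/n,1].
\]

On the part of $(-\infty,0]$ where $\dist(x,E)\ge1/2$ we have $MG\le n\varphi/2$, so the integral of $e^{2MG-2n\varphi}$ over it is bounded. The set where $\dist(x,E)\le t$ has measure $O(t^{1/3})$. Splitting at $\log(1/t)=n^{1/(1+\tau)}$, we see that the integral over $\dist(x,E)\le1/2$ is $O(\exp(CM-cn^{1/(1+\tau)}))=O(1)$. For fixed $S>0$ we have $MG\lesssim Y$ on $[0,Sn^{-2/3}]$. On the other hand, if $a_1>0$ is small, then $MG-n\varphi\ge cY^{3/2}$ on $[a_1M/n,2a_1M/n]$. Hence
\[
\int_{-\infty}^{Sn^{-2/3}}p^2e^{-2nV}dx\le n^Ce^{CY},\qquad \int_\R p^2e^{-2nV}dx\ge n^{-C}e^{cY^{3/2}} .
\]
Since $Y$ is a positive power of $n$, the ratio of these integrals tends to $0$. As $\deg p<n$, the operator $K_n$ on $L^2(Sn^{-2/3},\infty)$ has an eigenvalue tending to $1$. All its eigenvalues lie in $[0,1]$, so $\det(I-K_n)$ on that space tends to $0$. This proves our last result.

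\begin{thm}\label{thm:sharp}
For every $\tau\in(0,2)$ there is a potential $V$ with $\omega(t)=O(\log^{-\tau}(1/t))$ that is real analytic near $b=\max\supp\mu$ and satisfies all the other hypotheses of Theorem~\ref{thm:soft}{\rm(a)} and {\rm(c)}, but for which
\[
n^{2/3}(x_{\max}-b)\to+\infty\qquad\text{in probability.}
\]
\end{thm}

\appendix
\section{The construction of the function $\Omega$}\label{app}

We prove Lemma~\ref{lem:fact}. All constants depend only on $\alpha$ and $A$. For an interval $I$ in the support we have $\nu(I)\asymp|I|(|I|+\dist(0,I))^\alpha$. Hence, with $a_1=\min(1,\kappa)$ and $a_2=\max(1,\kappa)$,
\begin{equation}\label{doubling}
(|I'|/|I|)^{a_2}\lesssim\nu(I')/\nu(I)\lesssim(|I'|/|I|)^{a_1},\qquad I'\subset I .
\end{equation}

Suppose first that the mass is finite. Divide the support into intervals $I_j$ of mass $1$, with lengths $\ell_j$ and centres of mass $x_j$. By \eqref{doubling}, adjacent intervals have comparable lengths. Put $\zeta_j=x_j-i\ell_j$ and $S(z)=\prod_j(z-\zeta_j)$. For real $x$,
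\[
\Big|\log|x-\zeta_j|-\int_{I_j}\log|x-t|\,d\nu(t)\Big|\lesssim\frac{\ell_j^2}{|x-\zeta_j|^2}.
\]
If $\dist(x,I_j)\ge\ell_j$, this follows from Taylor's formula, the linear term vanishing by the choice of $x_j$. Otherwise $|x-\zeta_j|\asymp\ell_j$, and the upper bound in \eqref{doubling} shows that the left side is $O(1)$.

To sum these errors we may assume that $x$ lies in some $I_i$, since each term decreases as $x$ moves away from the support. Let $I$ be the convex hull of $I_i\cup I_j$. Then $|I|\asymp|x-\zeta_j|\asymp\ell_i+|x-t|$ for $t\in I_j$. By \eqref{doubling},
\[
\ell_j/|I|\lesssim\nu(I)^{-1/a_2}\lesssim(\ell_i/|I|)^{a},\qquad a=a_1/a_2 .
\]
Therefore
\[
\sum_j\frac{\ell_j^2}{|x-\zeta_j|^2}\lesssim\int_\R\frac{\ell_i^{\,a}\,dt}{(\ell_i+|x-t|)^{1+a}}\lesssim1 .
\]
So $\log|S|-U^\nu$ is bounded on $\R$. It is harmonic in the upper half-plane and vanishes at infinity, so it is bounded there too. In the lower half-plane $|S(z)|\le|S(\bar z)|$. Thus $\Omega=Se^{-g_\nu}$ has the required bounds, and
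\[
\Omega_+e^{-i\pi N_\nu}=Se^{-U^\nu}=\Omega_-e^{i\pi N_\nu}.
\]

If $\nu$ is carried by all of $J$, apply this to its restrictions to compact intervals of integer mass that increase to $J$. A subsequence of the resulting functions converges locally uniformly off $\R$, and their boundary values converge weak$^*$ in $L^\infty$. The bounds and the boundary relation pass to the limit. \qed

\end{document}
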